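\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\sM}{\mathscr M}
\newcommand{\sK}{\mathscr K}
\newcommand{\sX}{\mathscr X}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\title[2d SHF: equivalent, never comparable, to a GMC]{The critical 2d Stochastic Heat Flow is equivalent, but never comparable, to a Gaussian Multiplicative Chaos}
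\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Caravenna, Sun and Zygouras proved that the critical $2d$ Stochastic Heat Flow (SHF) is not a Gaussian Multiplicative Chaos (GMC), and asked whether it is absolutely continuous with respect to one. We show that, for every GMC and every coupling, there is almost surely no open set on which the two measures are within constant factors of each other. In particular their laws are locally singular. Nevertheless the question has a positive answer: the SHF at a fixed time can be coupled with an explicit GMC so that the two measures are almost surely mutually absolutely continuous. We also prove the conjecture of the same authors on the short-distance behaviour of the correlation kernels.
\end{abstract}

\maketitle

\section{Introduction}

The critical $2d$ Stochastic Heat Flow (SHF) of \cite{CSZ23a} gives a meaning to the equation
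\[
\partial_t u=\tfrac12\Delta u+\beta\,\xi\,u\,,\qquad t>0,\ x\in\R^2,
\]
driven by space-time white noise $\xi$, at the critical tuning of $\beta$. At a fixed time it is a singular random measure. The best understood measures of this kind are the exponentials of generalised Gaussian fields, known as Gaussian Multiplicative Chaos (GMC). By comparing moments, Caravenna, Sun and Zygouras \cite{CSZ23b} showed that the SHF does not have the law of a GMC.

In this paper we determine how close to a GMC the SHF can be. It is a GMC multiplied by a positive and finite density, but the logarithm of such a density is never locally bounded. We fix the normalisation first, then state the results, and then describe earlier work and the ideas of the proofs.

\subsection{Reminder: the SHF with flat initial data}
Fix $\vartheta\in\R$ and $T>0$, and let $g_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$. We normalise the SHF $\sZ_{s,t}(\mathrm dx,\mathrm dy)$ with parameter $\vartheta$ to have mean $g_{t-s}(y-x)\dd x\dd y$, and we set
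\[
\sZ_t(\mathrm dy):=\sZ_{0,t}(\R^2,\mathrm dy)\,.
\]
This measure is stationary and has mean $\mathrm dy$. The marginal studied in \cite{CSZ23b} has the law of $\varphi\mapsto\frac14\sZ_t(\varphi(\cdot/\sqrt2))$, so our results apply to it as well.

\subsection{Main results I: comparison with GMC}
We use the term GMC in a wide sense, see Section~\ref{sec:gmc}. The covariance and the reference measure are arbitrary, and neither stationarity nor finite moments are assumed.

\begin{theorem}[No GMC is comparable to the SHF]\label{th:no}
Let $\sM$ be any GMC on $\R^2$, coupled in any way with $\sZ_T$. Almost surely, there is no nonempty open set $O$ and no $C<\infty$ such that
\[
C^{-1}\sM\le\sZ_T\le C\sM\qquad\text{as measures on }O\,.
\]
In particular, for every nonempty open set $O$, the laws of $\sZ_T|_O$ and $\sM|_O$ are mutually singular.
\end{theorem}

The last assertion follows from the first, because two laws that are not singular can be coupled so as to agree with positive probability.

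It was asked in \cite[Section~1.2]{CSZ23b} whether the SHF is absolutely continuous with respect to some GMC. If the question is about laws, Theorem~\ref{th:no} says no. If it is about the random measures themselves, the answer is yes. Let $\sM^*$ be the GMC, with Lebesgue reference measure, of the stationary Gaussian field with covariance
\begin{equation}\label{eq:k}
\mathsf k(x-y):=\int_0^{1/e}\frac{e^{-|x-y|^2/4s}}{s\log\frac1s}\dd s\ \sim\ \log\log\frac1{|x-y|}\qquad\text{as }|x-y|\to0\,.
\end{equation}

\begin{theorem}[The SHF is equivalent to a GMC]\label{th:yes}
There is a coupling under which $\sZ_T$ and $\sM^*$ are almost surely mutually absolutely continuous.
\end{theorem}

Note that $\sM^*$ depends on neither $T$ nor $\vartheta$. Every almost sure property of the null sets of $\sZ_T$ can thus be read off this one Gaussian model.

\subsection{Main results II: asymptotics of the moments}
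Let $\sK^{(n)}(x_1,\dots,x_n)$ be the density of $\E[\sZ_T^{\otimes n}]$, given by the series of collision diagrams in \cite{GQT21} and \cite[Section~2.3]{CSZ23b}. One has $\sK^{(2)}(x,y)\sim C_{T,\vartheta}\log\frac1{|x-y|}$ near the diagonal. Throughout, $\varphi_\eps$ denotes either $g_{\eps^2}$ or the uniform probability density on the disc of radius $\eps$.

\begin{theorem}[Factorisation of the moments]\label{th:mom}
For every $n\ge3$, the ratio
\[
\mathscr R^{(n)}(x_1,\dots,x_n):=\frac{\sK^{(n)}(x_1,\dots,x_n)}{\prod_{i<l}\sK^{(2)}(x_i,x_l)}
\]
extends to a continuous function on $(\R^2)^n$, bounded away from $0$ and $\infty$, with $\mathscr R^{(n)}(0)>1$. Moreover, for every $p\in\R$ there is $c_p\in(0,\infty)$ such that
\begin{equation}\label{eq:cp}
\E[\sZ_T(\varphi_\eps)^p]\sim c_p\,\big(\log\tfrac1\eps\big)^{p(p-1)/2}\qquad\text{as }\eps\downarrow0\,.
\end{equation}
\end{theorem}

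Hence $\sK^{(n)}\sim\mathscr C\prod_{i<l}\log\frac1{|x_i-x_l|}$ as the points merge, at arbitrary relative rates, with $\mathscr C>(C_{T,\vartheta})^{\binom n2}$. This is the conjecture in \cite[Section~1.5]{CSZ23b}.

\subsection{Background}
Several results after \cite{CSZ23b} point to a log-normal behaviour at small scales. The SHF is singular with respect to Lebesgue measure \cite{CSZ25}. Gu and Tsai \cite{GT26} proved a central limit theorem for $\log\sZ_T(g_{\eps^2})$ by decoupling geometric time scales, and Ganguly and Nam \cite{GN26} found the number of small balls that carry the mass. Liu and Zygouras \cite{LZ24} identified the exponent in \eqref{eq:cp} for integer $p$. Liu and Xie \cite{LX26} then proved \eqref{eq:cp} up to multiplicative constants for all real $p$, using a Gaussian convexity inequality, see \cite{Che23}. Their negative moment bounds are an essential input for us.

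In the other direction, the Critical 2D KPZ Process was constructed in \cite{B+26} as the renormalised logarithm of the SHF, and its averages against non-negative test functions were shown not to be Gaussian. Together with \cite{CSZ23b}, this is the closest result to Theorem~\ref{th:no} that we know. Both statements exclude an equality of laws, which leaves room for absolute continuity of the laws and for bounded densities. Clark and Tsai \cite{CT25} found a conditional GMC structure on path space, where the reference measure is itself built from the SHF. A non-Gaussian chaos which is absolutely continuous with respect to a GMC was exhibited by Saksman and Webb \cite{SW20} for the Riemann zeta function. There the density is continuous.

Our proofs use the martingale measure of the SHF, due to Nakashima \cite{Nak25} and Y.-T.~Chen \cite{Che25}. We show that, at time distance $e^{-j}$ from $T$, its quadratic variation is close to that of a white noise of variance $4\pi/j$ multiplied by the local mass. The errors are summable in $j$, and this gives Theorems~\ref{th:yes} and~\ref{th:mom}. For Theorem~\ref{th:no} we identify the first correction, which makes the peaks of $\log\sZ_T$ higher than its valleys are deep. The difference is of order one only on events of probability $e^{-cj}$, so our estimates must survive a change of measure of that size.

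\subsection{Future perspectives}
We do not decide whether just one of the two inequalities in Theorem~\ref{th:no} can hold for a non-zero GMC. We also treat only a fixed time and flat initial data. It is natural to look for a version of Theorem~\ref{th:yes} for the whole flow.

\subsection{Organization of the paper}
\begin{itemize}
\item Sections~\ref{sec:shf} and~\ref{sec:gmc} list the known facts on the SHF and on GMC that we use.
\item Section~\ref{sec:flat} contains the local estimates common to all the proofs.
\item Sections~\ref{sec:no}, \ref{sec:yes} and~\ref{sec:mom}, which are independent of each other, prove the three theorems.
\end{itemize}
Constants $c,C$ may depend on $T$ and $\vartheta$ and may change from line to line.

\section{Martingales and moments of the critical $2d$ SHF}\label{sec:shf}

Let $G(u)=\int_0^\infty e^{(\vartheta-\gamma_{\mathrm E})v}\,u^{v-1}\Gamma(v)^{-1}\dd v$, where $\gamma_{\mathrm E}$ is Euler's constant, and let $\bar G(u)=\int_0^uG$. By \cite[Proposition~1.6]{CSZ19}, as $u\downarrow0$,
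\begin{equation}\label{eq:G}
G(u)=\frac{1+O(1/\log\frac1u)}{u\log^2\frac1u}\,,\qquad \bar G(u)=\frac{1+O(1/\log\frac1u)}{\log\frac1u}\,.
\end{equation}

\subsection{The martingale measure}
The SHF has a continuous version and independent increments. It satisfies the Chapman--Kolmogorov identity, where the composition is a limit in probability after mollifying the middle variable \cite{CM24,Tsa24}. Let $(\cF_t)$ be its augmented filtration. By \cite{Nak25,Che25} there is a continuous orthogonal martingale measure $W$ such that
\begin{equation}\label{eq:mild}
\sZ_t(\varphi)=\sZ_s(g_{t-s}*\varphi)+\int_s^t\!\!\int (g_{t-b}*\varphi)(w)\,W(\mathrm db,\mathrm dw)\,.
\end{equation}
We denote by $A$ its covariation measure on $[0,T]\times\R^2$, so that $\br{\int\phi\dd W,\int\phi'\dd W}=\int\phi\phi'\dd A$. For $t\le T$ and $a>t$ we define
\[
U_t(a,z):=\sZ_t\big(g_{a-t}(z-\cdot)\big)\,,\qquad M_t(x):=U_t(T,x)\,,\qquad N_t(x):=\int_0^t\frac{\mathrm dM_b(x)}{M_b(x)}\,.
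\]
Then $U_t(a,z)$ solves the heat equation in $(a,z)$, and it is a martingale in $t$ with $\mathrm dU_t(a,z)=\int g_{a-t}(z-w)W(\mathrm dt,\mathrm dw)$. Also $\log M=N-\frac12\br N$.

The second moment formula of the SHF (see \cite[Section~2.1]{CSZ23b}) takes the form
\begin{equation}\label{eq:EA}
\begin{gathered}
\E\big[A(f\ind_{(t,T]})\,\big|\,\cF_t\big]=\int_t^T\!\!\int U_t(a,z)^2\,\Gamma f(a,z)\dd z\dd a\,,\\
\text{where}\qquad\Gamma f(a,\cdot):=4\pi\int_a^TG(b-a)\,g_{(b-a)/2}*f(b,\cdot)\dd b\,.
\end{gathered}
\end{equation}
Indeed, for $f(b,\cdot)=(g_{t'-b}*\varphi)(g_{t'-b}*\varphi')\ind_{b\le t'}$ this is the formula for the conditional covariance of $\sZ_{t'}(\varphi)$ and $\sZ_{t'}(\varphi')$, and such functions determine a measure. In particular $\E[A]$ has a bounded density.

\subsection{Moment bounds}
We use two results of \cite{LX26}. The first is that \eqref{eq:cp} holds for discs up to constant factors. We need only the following consequence: for every $p\in\R$,
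\begin{equation}\label{eq:poly}
\E[\sZ_t(\varphi_\eps)^p]\le C_p\,\big(\log(e+\tfrac1\eps)\big)^{C_p}\qquad\text{for all }t\le T,\ \eps>0\,.
\end{equation}
The extension to heat kernels and to $t<T$ is by Jensen's inequality. A heat kernel is a mixture of uniform densities on discs, and $\sZ_t(\varphi)$ has the law of the conditional mean of $\sZ_T(\varphi)$ given the flow on $[T-t,T]$.

The second result says that if $\log Y$ is a limit in law of convex functions of Gaussian vectors and $\E[Y]=1$, then
\begin{equation}\label{eq:LX}
\E[Y^{-p}]\le\E[Y^2]^{p(p+1)/2}\qquad\text{for all }p>0\,.
\end{equation}
As shown in \cite{LX26}, this applies to $Y=\sZ_T(S)/|S|$ for compact $S$ with $|S|>0$. It also applies to the conditional law of $M_t(x)/M_s(x)$ given $\cF_s$, for $s<t<T$. To see this, note that for non-negative, non-zero $\varphi,\varphi'\in C_c(\R^2)$, the variable $\log\sZ_{s,t}(\varphi\otimes\varphi')$ is a limit in law of log-partition functions of Gaussian polymers, which are convex in the disorder. By Chapman--Kolmogorov, $M_t(x)$ is an almost sure limit of variables $\sZ_{s,t}(\varphi\otimes\varphi')$ with $\cF_s$-measurable test functions, and $\sZ_{s,t}$ is independent of $\cF_s$.

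\section{GMC and its shifts}\label{sec:gmc}

Let $\xi=(\xi_i)_{i\ge1}$ be i.i.d.\ standard Gaussian variables, with joint law $\mu$. We call \emph{GMC} any locally finite random measure $\sM=\sM(\xi)$ on $\R^2$ for which there are Borel functions $h_i:\R^2\to\R$ such that, for each finitely supported sequence $v$,
\begin{equation}\label{eq:shift}
\sM(\xi+v)=e^{h_v}\,\sM(\xi)\quad\text{a.s.},\qquad\text{where }h_v:=\textstyle\sum_iv_ih_i\,.
\end{equation}
This is Shamov's definition \cite{Sha16} of the chaos of the field $\sum_i\xi_ih_i$, without his assumption on the expectation. It covers Kahane's construction \cite{Kah85}, the uniformly integrable approximations treated in \cite{Sha16}, and critical chaos.

Let $\mathbb V$ be the countable group of finitely supported rational sequences. Shifts by $\mathbb V$ preserve the null sets of $\mu$. By Kolmogorov's zero-one law, a function of $\xi$ which is a.s.\ invariant under these shifts is a.s.\ constant. In particular, the $\mathbb V$-translates of a set of positive measure cover almost every point.

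\section{Local flatness of the SHF}\label{sec:flat}

For large integers $j$ we set
\[
t_j:=T-e^{-j}\,,\qquad I_j:=[t_j,t_{j+1}]\,,\qquad\lambda_t:=\log\tfrac1{T-t}\,,
\]
and we write $\Delta_j$ for the increment of a process over $I_j$. Events indexed by $j$ are called \emph{negligible} if their probability is $O(j^{-p})$ for every $p$, uniformly in any other parameter. By \eqref{eq:poly} and Doob's inequality, each moment of $\sup_{t\le t_{j+1}}M_t(x)^{\pm1}$ is bounded by a power of $j$. The same holds for $\br{N(x)}_{t_{j+1}}$, by $\br N=2N-2\log M$ and the Burkholder--Davis--Gundy (BDG) inequality. Negligible events therefore contribute $O(j^{-p})$ to the moments of these variables.

Fix $x\in\R^2$, which we often omit from the notation. For $t<a\le T$ and $z\in\R^2$ let
\[
\omega_t(a,z):=\frac{T-t}{a-t}\,\exp\Big(\frac{|z-x|}{\sqrt{T-t}}\Big)\ge1\,.
\]
This weight is non-decreasing in $t$. We say that the time $t$ is \emph{flat} (at $x$) if
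\begin{equation}\label{eq:flat}
\Big|\frac{U_t(a,z)}{M_t(x)}-1\Big|\le\lambda_t^{-2/5}\,\omega_t(a,z)^{1/8}\qquad\text{for all }a\in(t,T],\ z\in\R^2\,.
\end{equation}
Let $\mathsf F_j(x)$ be the event that every $t\in I_j$ is flat.

A \emph{tilt from scale $k$} is a measure $\Q=\exp(\Lambda_T-\frac12\br\Lambda_T)\,\P$, where $\Lambda$ is a continuous martingale which vanishes on $[0,t_k]$, is constant after some $t_{k'}$, and has $\Delta_j\br\Lambda\le1$ for all $j$. By Cauchy--Schwarz, for $i<j$ and $B\in\cF_{t_j}$,
\begin{equation}\label{eq:transfer}
\Q(B)^2\le e^{j-i}\,\big\|\P(B\,|\,\cF_{t_i})\big\|_\infty\qquad\text{and}\qquad\Q(B)^2\le e^{j}\,\P(B)\,.
\end{equation}

\begin{proposition}[Flatness]\label{pr:flat}
The events $\mathsf F_j(x)^c$ are negligible. Moreover, $\Q(\bigcap_{j\ge k}\mathsf F_j(x))\to1$ as $k\to\infty$, uniformly over tilts $\Q$ from scale $k$.
\end{proposition}

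Next we control $A$. Define
\[
f_j^x(t,z):=e^j\,g_{T-t}(z-x)\,\ind_{I_j}(t)\,,\qquad\hat g_s(w):=g_s(w)\,e^{|w|/\sqrt s}\,.
\]
For $t\in I_j$ we have $g_{T-t}(z-x)^2\le f_j^x(t,z)$ and $\hat g_{T-t}(z-x)^2\le Cf_j^x(t,z)$.

\begin{proposition}[Quadratic variation]\label{pr:A}
Let $f$ be deterministic with $|f|\le f_j^x$, and let $m=M_{t_j}(x)$. Let $\mathsf G_j(x,f)$ be the event that $\mathsf F_j(x)$ holds and
\begin{equation}\label{eq:good}
\sup_{t\in I_j}\Big|\frac{M_t(x)}m-1\Big|\le j^{-2/5},\qquad\frac{A(f_j^x)}{m^2}\le\frac{10}j\,,\qquad\Big|\frac{A(f)}{m^2}-\frac{4\pi}j\iint f\Big|\le Cj^{-7/5}.
\end{equation}
For suitable $c,C$, not depending on $f$, we have $\P(\mathsf F_j(x)\setminus\mathsf G_j(x,f)\,|\,\cF_{t_j})\le Ce^{-cj^{1/5}}$.
\end{proposition}

We prove these propositions after two preliminary lemmas.

\subsection{A crude bound and an It\^o formula}

\begin{lemma}\label{le:crude}
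The variable $\Xi_j:=\sup_{t\in I_j}\sup_{a,z}U_t(a,z)\,\omega_t(a,z)^{-1/16}$ satisfies $\E[\Xi_j^p]\le C_pj^{C_p}$ for all $p\ge1$.
\end{lemma}

\begin{proof}
For $i\ge0$ let $u=2^{-i}e^{-j}$ and consider $a-t\in[u/2,u]$. Cover $I_j\times\R^2$ by boxes $[t',t'+u]\times(z'+[0,\sqrt u]^2)$. For $(t,z)$ in such a box, a comparison of heat kernels gives $U_t(a,z)\le CU_t(t'+3u,z')$. By Doob's inequality and \eqref{eq:poly}, the supremum over the box has $p$-th moment at most $C_p(i+j)^{C_p}$. On the box, $\omega\ge c\,2^i\exp(e^{j/2}|z'-x|)$. Summing over the boxes and over $i$, we get $\E[\Xi_j^p]\le C_p\sum_i(i+j)^{C_p}2^{2i-ip/16}$. This proves the claim for $p>32$, hence for all $p$.
\end{proof}

Set
\[
R_t:=\sup_{a,z}U_t(a,z)\,\omega_t(a,z)^{-1/8}\,.
\]
Since $\Xi_j<\infty$, large values of $\omega$ contribute uniformly little to this supremum, so $R$ is continuous. At flat times $R_t\le2M_t$.

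We will use the following smoothing estimate. If $|U_t-b|\le r\,\omega_t^{1/8}$ everywhere, for some numbers $b,r$, then
\begin{equation}\label{eq:smooth}
\sqrt{a-t}\,|\nabla_zU_t(a,z)|+(a-t)\,|\partial_aU_t(a,z)|\le Cr\,\omega_t(a,z)^{1/8}\,.
\end{equation}
It follows by differentiating $U_t(a,\cdot)-b=g_{(a-t)/2}*(U_t(\frac{a+t}2,\cdot)-b)$ in space, once or twice.

Now let $|\psi(a,z)|\le\gamma(a)\,g_{T-a}(z-x)$, where $\gamma$ is integrable and is bounded away from $a=T$. Define
\[
V_t^\psi:=\int_t^T\!\!\int\psi(a,z)\,U_t(a,z)^2\dd z\dd a\,,\qquad\Phi_t^\psi(w):=\int_t^T\!\!\int\psi(a,z)\,U_t(a,z)\,g_{a-t}(z-w)\dd z\dd a\,.
\]
Lemma~\ref{le:crude} shows that $V^\psi$ is continuous. For the same reason, \eqref{eq:EA} holds at stopping times for the functions $f$ used below. The product $g_{T-a}(z-x)g_{a-t}(z-w)$ equals $g_{T-t}(w-x)$ times a Brownian bridge density in $z$, so
\begin{equation}\label{eq:Phi}
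|\Phi_t^\psi(w)|\le CR_t\,\hat g_{T-t}(w-x)\int_t^T\gamma(a)\Big(\frac{T-t}{a-t}\Big)^{1/8}\dd a\,.
\end{equation}
The next lemma is close to the exact formula for $A$ in \cite{Che25}.

\begin{lemma}\label{le:ito}
If $V^\psi$ is a semimartingale on $I_j$, its local martingale part is $2\int\Phi^\psi\dd W$.
\end{lemma}

\begin{proof}
By localisation we may assume that $R$, $A(f_j^x)$ and the total variation of the drift of $V^\psi$ are bounded. Constants may depend on these bounds, on $j$ and on $\gamma$. Define $V^\eta$ and $\Phi^\eta$ by restricting the integrals to $a>t+\eta$. Then $|V^\psi-V^\eta|\le C\eta^{3/4}$. By It\^o's formula and the stochastic Fubini theorem, $V^\eta$ has martingale part $2\int\Phi^\eta\dd W$ and drift
\[
-\int\psi(t+\eta,z)\,U_t(t+\eta,z)^2\dd z\dd t+\int_w\Big(\int_{t+\eta}^T\!\int\psi(a,z)\,g_{a-t}(z-w)^2\dd z\dd a\Big)A(\mathrm dt,\mathrm dw)\,.
\]
The total variation of this drift is at most $C\eta^{-1/4}+C\log\frac1\eta$. It\^o's formula for $(V^\psi-V^\eta)^2$ now gives $\E[\Delta_j\br{V^\psi-V^\eta}]\le C\eta^{1/2}$. Finally $\Phi^\eta\to\Phi^\psi$ in $L^2(A)$, by \eqref{eq:Phi} and dominated convergence.
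\end{proof}

\subsection{Proof of Proposition~\ref{pr:flat}}
For a large integer $k$ put
\[
\ell:=\lceil\log^2k\rceil\,,\qquad s:=t_k\,,\qquad m:=M_s\,,\qquad\sigma:=\inf\{t\ge s:R_t\ge e^\ell m\}\wedge t_{k+8\ell}\,.
\]
The point of the next lemma is that its probability bound is conditional on $\cF_s$.

\begin{lemma}\label{le:step}
There is $C_0$ such that the following holds for all small $\delta>0$ and all large $k$. There is an event $\mathsf B_k\in\cF_{t_{k+8\ell}}$ with $\P(\mathsf B_k\,|\,\cF_s)\le e^{-10\ell}$ such that, on $\{R_s<e^\ell m\}\setminus\mathsf B_k$,
\begin{equation}\label{eq:step}
\Big|\log\frac{U_t(a,z)+m}{U_s(a,z)+m}\Big|\le C_0\,k^{-1/2}\big(\ell+\log\omega_t(a,z)\big)^{3/2}
\end{equation}
whenever $t\in[s,\sigma]$ and $\omega_t(a,z)\le e^{\delta k}$.
\end{lemma}

\begin{proof}
Fix an integer $L\in[\ell,2\delta k]$ and a point $(a,z)$. Consider the martingale $\tilde U_t:=U_{t\wedge\sigma}(a,z)+m$ on the interval of times $t\in[s,t_{k+8\ell}]$ with $t<a$ and $\omega_t(a,z)\le e^{L+1}$. On this interval $a-t\ge e^{-k-10L}$. We can thus split it into at most $10L$ pieces $[b_0,b_1]$ with $a-b_1\ge(a-b_0)/e$.

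\emph{Step 1: conditional variance.} Let $\tau\in[b_0,b_1]$ be a stopping time. Apply \eqref{eq:EA} with $f(b,w)=g_{a-b}(z-w)^2\ind_{b\le b_1}$. Using $g_r^2=g_{r/2}/(4\pi r)$ and \eqref{eq:G}, we find
\[
\operatorname{Var}(\tilde U_{b_1}\,|\,\cF_\tau)\le\frac Ck\,\ind_{\tau<\sigma}\int_\tau^{b_1}\!\!\int\big(U_\tau(b,w)\,g_{a-b}(z-w)\big)^2\dd w\dd b\,.
\]
We bound the inner integral in two ways. First, the function $U_\tau(b,\cdot)\,g_{a-b}(z-\cdot)$ is $U_\tau(a,z)$ times a mixture of Brownian bridge densities, each with variance at least $(b-\tau)/e$. So the inner integral is at most $C\,U_\tau(a,z)^2/(b-\tau)$. Second, since $R_\tau\le e^Lm$, it is at most $e^{CL}m^2e^{3k/4}(b-\tau)^{-1/4}$. We use the second bound for $b-\tau\le e^{-k-C'L}$, with $C'$ large, and the first bound otherwise. This gives
\[
\operatorname{Var}(\tilde U_{b_1}\,|\,\cF_\tau)\le\kappa\,\tilde U_\tau^2\,,\qquad\kappa:=CL/k\,,
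\]
and $\kappa\le\frac18$ if $\delta$ is small.

\emph{Step 2: exponential tails.} We use the standard passage from a reverse H\"older inequality to a BMO bound, see \cite{Kaz94}. Let $\tilde N=\int\mathrm d\tilde U/\tilde U$. Given $\cF_\tau$, the process $\tilde U$ reaches $\tilde U_\tau/2$ before $b_1$ with probability at most $4\kappa\le\frac12$. Until it does, $\br{\tilde N}$ grows by at most $4\kappa$ in conditional mean. Iterating, we get $\E[\br{\tilde N}_{b_1}-\br{\tilde N}_\tau\,|\,\cF_\tau]\le8\kappa$. Khasminskii's lemma then yields
\[
\E\big[\exp\big((\br{\tilde N}_{b_1}-\br{\tilde N}_{b_0})/(16\kappa)\big)\,\big|\,\cF_{b_0}\big]\le2\,.
\]
Multiply over the pieces, and apply Markov's inequality and the exponential martingale inequality. Outside an event of conditional probability $e^{-60L}$, the total bracket of $\tilde N$ is at most $C\kappa L$ and $\sup|\tilde N|\le C\sqrt\kappa\,L$. Hence $\sup_t|\log(\tilde U_t/\tilde U_s)|\le Ck^{-1/2}L^{3/2}$.

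\emph{Step 3: union bound.} Only points with $a\in[s,T]$ and $|z-x|\le(L+1)e^{-k/2}$ are concerned. Take a grid in this region with mesh $e^{-k-15L}$ in $a$ and $e^{-k/2-15L}$ in $z$. It has at most $e^{46L}$ points. Let $\mathsf B_k$ be the union of the exceptional events of Step~2, over all grid points and all $L$. Its conditional probability is at most $\sum_{L\ge\ell}e^{-14L}\le e^{-10\ell}$.

Given $(t,a,z)$ as in the statement, take $L=\ell\vee\lceil\log\omega_t(a,z)\rceil$. By \eqref{eq:smooth}, moving $(a,z)$ to the nearest grid point changes $U_t$ and $U_s$ by at most $me^{-L}$. This proves \eqref{eq:step}.
\end{proof}

Fix $\delta$ so small that, for $\omega\le e^{\delta k}$ and large $k$, the right side of \eqref{eq:step} is at most $1+\frac1{16}\log\omega$. Let
\[
\Xi:=\max_{k\le j<k+8\ell}\Xi_j\,,\qquad\mathsf B_k':=\{\Xi>e^{\delta k/32}m\}\,.
\]
By Lemma~\ref{le:crude} and \eqref{eq:poly}, we have $\P(\mathsf B_k')\le Ce^{-10k}$, and the event $\{\Xi\ge e^\ell m\}$ is negligible. We claim that on $\{R_s<e^\ell m\}\setminus(\mathsf B_k\cup\mathsf B_k')$,
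\begin{equation}\label{eq:claim}
M_t\le2m\ \text{ for all }t\in[s,\sigma]\,,\qquad\text{and every }t\in[t_{k+4\ell},\sigma]\text{ is flat}\,.
\end{equation}
Indeed, \eqref{eq:step} at $(T,x)$ gives $M_t/m=1+O(k^{-1/2}\ell^{3/2})$. Now let $t\ge t_{k+4\ell}$ and write $\omega=\omega_t(a,z)$. If $\omega\le e^{\delta k}$, then $|z-x|\le ke^{-2\ell}e^{-k/2}$ and $T-a\le e^{-4\ell}e^{-k}$. So $|U_s(a,z)-m|\le Cke^{-\ell}m$ by \eqref{eq:smooth}, and \eqref{eq:step} gives
\[
|U_t(a,z)/m-1|\le Ck^{-1/2}\ell^{3/2}\omega^{1/8}\,.
\]
If $\omega>e^{\delta k}$, then $U_t(a,z)+m\le\Xi\,\omega^{1/16}+m\le2me^{-\delta k/32}\omega^{1/8}$. In both cases \eqref{eq:flat} follows, which proves \eqref{eq:claim}.

If $\Xi<e^\ell m$ then $\sigma=t_{k+8\ell}$. So all times in $[t_{k+4\ell},t_{k+8\ell}]$ are flat outside a negligible event. This is the first assertion of the proposition.

Now let $\Q$ be a tilt from scale $k_0$. By \eqref{eq:transfer}, $\Q(\mathsf B_k\cup\mathsf B_k')\le Ce^{-\ell}$ for every large $k$. Also $\Q=\P$ on $\cF_{t_{k_0}}$. Thus, with $\Q$-probability tending to one as $k_0\to\infty$, all times in $[t_{\lceil k_0/2\rceil},t_{k_0}]$ are flat and no $\mathsf B_k\cup\mathsf B_k'$ with $k\ge k_0/2$ occurs. On this event we argue by induction on $k$. Suppose that all times in $[t_k,t_{k+4\ell}]$ are flat. Then $R_s\le2m$, and by \eqref{eq:claim} all times in $[s,\sigma]$ are flat. Hence $R_\sigma\le4m$, and the continuity of $R$ forces $\sigma=t_{k+8\ell}$. This gives the induction hypothesis for $k+1$.\qed

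\subsection{Proof of Proposition~\ref{pr:A}}
Let $\psi=\Gamma f$. It vanishes for $a>t_{j+1}$, and $|\psi(a,z)|\le Cj^{-1}e^jg_{T-a}(z-x)$ for $a\in I_j$, by \eqref{eq:G}. By \eqref{eq:EA}, the process $V_t^\psi+A(f\ind_{[0,t]})$ is a martingale. Lemma~\ref{le:ito} gives
\begin{equation}\label{eq:AV}
A(f\ind_{[0,t]})+V_t^\psi=V_{t_j}^\psi+2\int_{t_j}^t\!\int\Phi^\psi\dd W\,,\qquad t\in I_j\,.
\end{equation}
We may assume that $t_j$ is flat. Then \eqref{eq:flat} and \eqref{eq:G} yield
\[
\frac{V^\psi_{t_j}}{m^2}=4\pi\iint f(b,w)\,\bar G(b-t_j)\dd w\dd b+O(j^{-7/5})=\frac{4\pi}j\iint f+O(j^{-7/5})\,.
\]

Let $\tau$ be the first time in $I_j$ at which $R_t\ge3M_t$, or $M_t\ge2m$, or $A(f_j^x\ind_{[0,t]})\ge10m^2/j$. Set $\tau=t_{j+1}$ if there is no such time. Before $\tau$ we have $(\Phi^\psi)^2\le Cm^2j^{-2}f_j^x$, by \eqref{eq:Phi}. So on $[t_j,\tau]$ the stochastic integral in \eqref{eq:AV} has bracket at most $Cm^4j^{-3}$, and $M$ has bracket at most $10m^2/j$. The exponential martingale inequality shows that, outside an event of conditional probability $Ce^{-cj^{1/5}}$, the following holds up to time $\tau$: $|M_t-m|\le mj^{-2/5}$, and the last term of \eqref{eq:AV} is at most $m^2j^{-7/5}$ in absolute value, both for $f$ and for $f_j^x$.

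Since $4\pi\iint f_j^x=4\pi(1-e^{-1})<8$, formula \eqref{eq:AV} for $f_j^x$ then gives $A(f_j^x\ind_{[0,\tau]})<9m^2/j$. On $\mathsf F_j(x)$ none of the three stopping conditions is met, so $\tau=t_{j+1}$. Now \eqref{eq:good} follows from \eqref{eq:AV}, because $V^\psi_{t_{j+1}}=0$.\qed

\subsection{Consequences}
Let
\[
c_j(x):=\frac1j\int_{e^{-j-1}}^{e^{-j}}e^{-|x|^2/4s}\,\frac{\mathrm ds}s\,,\qquad\rho_j(x):=\int\frac{f_j^x(t,z)}{M_t(x)^2}\,A(\mathrm dt,\mathrm dz)\,.
\]
On $\mathsf G_j(x,f)$ we have $\rho_j(x)<20/j$. The inequality $\sqrt{g_s(x-z)g_s(y-z)}\le(2\pi s)^{-1}e^{-|x-y|^2/8s}$ and Cauchy--Schwarz give
\begin{equation}\label{eq:CS}
0\le\Delta_j\br{N(x),N(y)}\le\exp\big(-\tfrac18e^j|x-y|^2\big)\sqrt{\rho_j(x)\rho_j(y)}\,.
\end{equation}
The same bound holds for stopped processes.

\begin{corollary}\label{co:br}
Uniformly in $x$ and $y$,
\[
\Delta_j\br{N(x),N(y)}=c_j(x-y)+O(j^{-7/5})\,,
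\]
both outside a negligible event and in every $L^p$.
\end{corollary}

\begin{proof}
Let $d=e^{j/2}|x-y|$. If $d>\log j$, use \eqref{eq:CS}. Otherwise let $\bar x=(x+y)/2$ and
\[
f(t,z):=g_{T-t}(x-z)\,g_{T-t}(y-z)\,\ind_{I_j}(t)\le e^{-d^2/4}f_j^{\bar x}(t,z)\,.
\]
Then $\frac{4\pi}j\iint f=c_j(x-y)\le e^{-d^2/4}/j$. On $\mathsf G_j(\bar x,e^{d^2/4}f)$, both $M_t(x)$ and $M_t(y)$ are equal to $M_{t_j}(\bar x)(1+O(j^{-2/5}e^{d/8}))$ for $t\in I_j$. The claim follows from \eqref{eq:good}.
\end{proof}

\begin{corollary}\label{co:ball}
If $e^{-j-1}<\eps^2\le e^{-j}$, then $|\sZ_T(\varphi_\eps)/M_{t_j}(0)-1|\le j^{-1/5}$ outside a negligible event.
\end{corollary}

\begin{proof}
Let $j'=j+\lceil\log^2j\rceil$. By \eqref{eq:mild} and the bounded density of $\E[A]$, the second moment of $\sZ_T(\varphi_\eps)-\int\varphi_\eps(y)M_{t_{j'}}(y)\dd y$ is $O(e^{j-j'})$. The part $|y|>e^{-j/2}\log j$ of the integral has mean $O(e^{-c\log^2j})$. By \eqref{eq:poly}, both terms are smaller than $M_{t_j}(0)/j$ outside a negligible event. For the remaining $y$, \eqref{eq:flat} and \eqref{eq:good} give $\|M_{t_{j'}}(y)/M_{t_j}(0)-1\|_p\le C_pj^{-1/4}$. Conclude by the inequalities of Minkowski and Markov.
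\end{proof}

Finally, set
\[
H_j(x):=\log M_{t_j}(x)+\tfrac12\log j\,,
\]
and let $\varphi_x^j$ be the uniform density on the disc of radius $e^{-j/2}$ centred at $x$. Up to an additive constant, the limit $H$ below is the KPZ field of \cite{B+26}. We give a proof because we need a rate.

\begin{corollary}\label{co:H}
Let $O$ be a disc and $\psi\in L^\infty(O)$. Then $\int H_j\psi$ converges in every $L^p$ to a limit $H(\psi)$, and
\begin{equation}\label{eq:H}
\|H(\psi)\|_2\le C_O\|\psi\|_{L^2}\,,\qquad\|H(\varphi_x^k)-H_k(x)\|_p\le C_p\,k^{-1/5}\,.
\end{equation}
\end{corollary}

\begin{proof}
By Corollary~\ref{co:br}, $H_{j+1}(x)-H_j(x)=\Delta_jN(x)+O(j^{-7/5})$ in $L^p$. Apply the BDG inequality to the martingale $\int\psi(x)N_t(x)\dd x$, using Corollary~\ref{co:br} again and $\int c_j\le Ce^{-j}/j$. For $k'>k$ we obtain
\[
\Big\|\int(H_{k'}-H_k)\,\psi\Big\|_p\le C_p\big(k^{-1/5}\|\psi\|_{L^1}+k^{-1/2}e^{-k/2}\|\psi\|_{L^2}\big)\,.
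\]
All the claims follow, since $\|\int H_k\varphi_x^k-H_k(x)\|_p\le C_pk^{-2/5}$ by Proposition~\ref{pr:flat}.
\end{proof}

\section{Proof of Theorem~\ref{th:no}: asymmetry via large tilts}\label{sec:no}

The theorem follows from two incompatible statements. The first says that $H$ is asymmetric in small discs. For $k<k'$ we write
\[
\alpha:=\tfrac1{10}\sqrt k\,,\qquad\Sigma:=\log(k'/k)\,,\qquad H_{k,k'}:=H_{k'}-H_k\,,
\]
and we let $Q$ be the disc of radius $e^{-k/2}$ around a fixed point $x_0$.

\begin{proposition}[Asymmetry]\label{pr:asym}
Let $k\to\infty$, and let $k'=k'(k)$ be any sequence which grows fast enough. Let $Q'\subset Q$ be deterministic Borel sets with $|Q'|\ge|Q|/2$, and define
\[
S_k^-:=\frac{e^{-\alpha^2\Sigma/2}}{|Q|}\int_Qe^{-\alpha H_{k,k'}(x)}\dd x\,,\qquad S_k^+:=\frac{e^{-\alpha^2\Sigma/2}}{|Q|}\int_{Q'}e^{\alpha H_{k,k'}(x)}\dd x\,.
\]
Then $(S_k^-)$ is tight. On the other hand, $\liminf_k\P(E\cap\{S_k^+\ge e^{\alpha/500}\})>0$ for every event $E$ of positive probability, on any extension of the probability space.
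\end{proposition}

The second says that a comparable GMC would pass its symmetry on to $H$.

\begin{proposition}[Reflection]\label{pr:refl}
Suppose that Theorem~\ref{th:no} fails. Then there are a disc $O$, a deterministic $\mathfrak m\in L^2(O)$ and, on an extension of the probability space,
\begin{itemize}
\item a second flow $\sZ'$, whose law is absolutely continuous with respect to that of $\sZ$,
\item an event $E$ of positive probability and a bounded measurable function $D$ on $E\times O$,
\end{itemize}
such that, for each $\psi\in L^\infty(O)$,
\begin{equation}\label{eq:refl}
H(\psi)+H'(\psi)=\int(\mathfrak m+D)\,\psi\qquad\text{a.s.\ on }E\,.
\end{equation}
Here $H'$ is the field of Corollary~\ref{co:H} built from $\sZ'$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:no}]
Assume \eqref{eq:refl}. Let $\eta=10^{-4}$, and let $D^*$ be the essential supremum of $D$ on $E\times O$. By Lebesgue's differentiation theorem and Fubini, we can choose a Lebesgue point $x_0$ of $\mathfrak m$ and shrink $E$, keeping $\P(E)>0$, so that $\lim_k\int D\varphi^k_{x_0}>D^*-\eta$ on $E$. Use \eqref{eq:refl}, \eqref{eq:H} and the flatness of $t_k$ at $x_0$ for both flows. On $E$, outside an event of vanishing probability, we get
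\begin{equation}\label{eq:low}
H_k(x)+H_k'(x)\ge\mathfrak m(x_0)+D^*-2\eta\qquad\text{for all }x\in Q\,.
\end{equation}

Let $Q':=\{x\in Q:\int\mathfrak m\varphi_x^{k'}\le\mathfrak m(x_0)+\eta\}$. Then $|Q'|\ge|Q|/2$ if $k$ is large and $k'$ is large given $k$. Let $Q''$ be the set of $x\in Q$ where $|H(\varphi_x^{k'})-H_{k'}(x)|$ or $|H'(\varphi_x^{k'})-H'_{k'}(x)|$ exceeds $\eta$. For fixed $k$, \eqref{eq:H} and Borel--Cantelli show that a.s.\ $|Q''|$ decays faster than any power of $k'$. By \eqref{eq:poly}, $\E\int_Qe^{2\alpha H_{k,k'}}$ grows at most like a power of $k'$. So, by Cauchy--Schwarz, we can take $k'(k)$ so large that $\int_{Q''}e^{\alpha H_{k,k'}}\le|Q|$ with probability tending to one.

On $E$, for almost every $x\in Q'\setminus Q''$, \eqref{eq:refl} gives $H_{k'}(x)+H'_{k'}(x)\le\mathfrak m(x_0)+D^*+3\eta$. Together with \eqref{eq:low}, this gives $H_{k,k'}(x)\le-H'_{k,k'}(x)+5\eta$. Therefore, on $E$ and outside an event of vanishing probability,
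\[
S_k^+\le1+e^{5\eta\alpha}\,S_k^-(\sZ')\,.
\]
The sequence $S_k^-(\sZ')$ is tight, by absolute continuity. Since $5\eta<1/500$, this contradicts Proposition~\ref{pr:asym}.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:asym}}
We compare $M_t^2$ with the positive process
\[
Y_t:=\int_t^T\!\!\int G(T-a)\,g_{(T-a)/2}(z-x)\,U_t(a,z)^2\dd z\dd a\,.
\]
By \eqref{eq:EA}, $\operatorname{Var}(M_{t_{k'}}\,|\,\cF_t)/k'$ is given by the same formula with $G(T-a)$ replaced by
\[
\frac{\ind_{a<t_{k'}}}{k'}\int_a^{t_{k'}}\frac{G(b-a)}{T-b}\dd b\,.
\]
As $k'\to\infty$ this function converges to $G(T-a)$, pointwise and boundedly away from $a=T$. Its integral over $[t,T]$ tends to $\bar G(T-t)$, so it also converges in $L^1$, by Scheff\'e's lemma. Hence
\begin{equation}\label{eq:Ylim}
\E[M_{t_{k'}}^2\,|\,\cF_t]/k'\longrightarrow Y_t\qquad\text{as }k'\to\infty\,,
\end{equation}
with an error bounded by $R_t^2$ times a deterministic null sequence. In particular $Y$ is a martingale. By Lemma~\ref{le:ito}, $\mathrm dY=2\int\Phi\dd W$, where $\Phi=\Phi^\psi$ for $\psi(a,z)=G(T-a)g_{(T-a)/2}(z-x)$. Define
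\[
J:=\int\chi\dd W\,,\qquad\chi_t(w):=\frac{\Phi_t(w)}{Y_t}-\frac{g_{T-t}(w-x)}{M_t}\,.
\]
Then $\mathrm dY/Y=2\,\mathrm d(N+J)$, and It\^o's formula gives the exact identity
\begin{equation}\label{eq:key}
\mathrm d\br N=-\mathrm d\log(Y/M^2)+2\dd J-4\dd\br{N,J}-2\dd\br J\,.
\end{equation}
The mixture $\int G(u)g_{s-u/2}\dd u$ which appears below is also the source of the strict inequality in \cite[Section~5.2]{CSZ23b}.

\begin{lemma}\label{le:Y}
Suppose that \eqref{eq:flat} holds at time $t$, possibly with an extra constant factor. Write $s=T-t$ and $\lambda=\lambda_t$. Then $Y_t/M_t^2=\lambda^{-1}(1+O(\lambda^{-1}))$, and
\[
\lambda M_t\,\chi_t(x+w)=q_s(w)+O\big(\lambda^{-2/5}\hat g_s(w)\big)\,,\qquad\text{where }q_s:=\int_0^s(g_{s-u/2}-g_s)\,\frac{\mathrm du}u\,.
\]
Moreover $|q_s|\le C\hat g_s$ and $\int g_s\,q_s=\frac{\log(4/3)}{4\pi s}$.
\end{lemma}

\begin{proof}
Take $x=0$. Using \eqref{eq:smooth} on $\{\omega_t\le2\}$, we improve \eqref{eq:flat} to
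\[
|U_t/M_t-1|\le C\lambda^{-2/5}(\omega_t-1)^{1/8}\,.
\]
Put $a=T-u$. In $Y_t$ the variable $z$ has density $g_{u/2}$. In $\Phi_t(w)$ it has weight $g_{s-u/2}(w)\le2g_s(w)$ times a Gaussian density, with variance at most $u$ and mean of norm at most $u|w|/s$. In both cases, taking $w=0$ in the first, the Gaussian average of $\omega_t-1$ is at most $C\frac{\sqrt{us}}{s-u}e^{2|w|/\sqrt s}$. Since $G(u)\le C/(u\lambda^2)$ for $u\le s$, Jensen's inequality gives
\[
\frac{Y_t}{M_t^2}=\bar G(s)+O(\lambda^{-12/5})\,,\qquad\frac{\Phi_t(w)}{M_t}=\int_0^sG(u)\,g_{s-u/2}(w)\dd u+O\big(\lambda^{-12/5}\hat g_s(w)\big)\,.
\]
This proves the first claim, and it shows that
\[
M_t\chi_t=\frac1{\bar G(s)}\int_0^sG(u)\,(g_{s-u/2}-g_s)\dd u+O(\lambda^{-7/5}\hat g_s)\,.
\]
Now use $|g_{s-u/2}-g_s|\le C\frac us\hat g_s$ and $\lambda uG(u)/\bar G(s)=1+O((1+\log\frac su)/\lambda)$, which follows from \eqref{eq:G}. Finally,
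\[
\int g_s\,q_s=\int_0^s\big(g_{2s-u/2}(0)-g_{2s}(0)\big)\frac{\mathrm du}u=\frac1{4\pi s}\int_0^1\frac{\mathrm dv}{4-v}=\frac{\log(4/3)}{4\pi s}\,.\qedhere
\]
\end{proof}

\emph{Tightness of $S_k^-$.} With probability tending to one, $t_k$ is flat at $x_0$. It is then flat at every $x\in Q$, up to a constant factor. If $k'$ is large enough, \eqref{eq:Ylim} and Lemma~\ref{le:Y} give
\[
\E\big[(M_{t_{k'}}(x)/M_{t_k}(x))^2\,\big|\,\cF_{t_k}\big]\le e^\Sigma(1+C/k)\qquad\text{for all }x\in Q\,.
\]
The conditional form of \eqref{eq:LX} now yields
\[
\E\big[e^{-\alpha H_{k,k'}(x)}\,\big|\,\cF_{t_k}\big]\le e^{-\alpha\Sigma/2}\big(e^\Sigma(1+C/k)\big)^{\alpha(\alpha+1)/2}\le Ce^{\alpha^2\Sigma/2}\,.
\]
Tightness follows from Markov's inequality.

\smallskip
\emph{Lower bound on $S_k^+$.} Assume $k'\ge k^2$. Let $\tau_x$ be the first time after $t_k$ at which one of the integrals $\rho_j(x)$, $j\ge k$, run up to that time, reaches $20/j$. Let $\Lambda^x$ be the martingale $\alpha(N(x)-N_{t_k}(x))$, started at $t_k$ and stopped at $\tau_x\wedge t_{k'}$, and let $\mathcal E^x:=\exp(\Lambda_T^x-\frac12\br{\Lambda^x}_T)$. By \eqref{eq:CS},
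\[
\Delta_j\br{\Lambda^x,\Lambda^y}\le\tfrac15\exp\big(-\tfrac18e^j|x-y|^2\big)\qquad\text{for }j\ge k\,.
\]
Thus $\Q^x:=\mathcal E^x\,\P$ is a tilt from scale $k$. Summing over $j$, we also get
\begin{equation}\label{eq:second}
\E[\mathcal E^x\mathcal E^y]\le C\,(e^k|x-y|^2)^{-1/5}\qquad\text{for }x,y\in Q\,.
\end{equation}

Apply Proposition~\ref{pr:A} with $f(t,z)=c\,(g_{T-t}\,q_{T-t})(z-x)\ind_{I_j}(t)$. By Proposition~\ref{pr:flat} and \eqref{eq:transfer}, the events $\mathsf G_j(x,f)$ hold for all $j\ge k$ with $\Q^x$-probability tending to one. In that case $\tau_x>t_{k'}$, and Lemma~\ref{le:Y} and \eqref{eq:good} give
\[
\Delta_j\br J=O(j^{-3})\,,\qquad\Delta_j\br{N,J}=j^{-2}\big(\log\tfrac43+O(j^{-2/5})\big)\,.
\]
From now on $N$, $J$ and their brackets stand for increments over $[t_k,t_{k'}]$. Then \eqref{eq:key} reads $\br N=\Sigma+2J+O(1/k)$. By Girsanov's theorem, $J-\br{J,\Lambda^x}$ is the increment of a $\Q^x$-local martingale. On the above event its bracket is $O(k^{-2})$, and $\br{J,\Lambda^x}=(\log\frac43+o(1))\,\alpha/k$. Since $\alpha\to\infty$ and $2\log\frac43>\frac12$, the event
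\[
\Omega_x:=\Big\{\tau_x>t_{k'}\,,\ \ \br{N(x)}\ge\Sigma+\frac\alpha{2k}\Big\}
\]
satisfies $\Q^x(\Omega_x)\to1$, uniformly in $x$. On $\Omega_x$,
\[
e^{\alpha H_{k,k'}(x)}=\mathcal E^x\exp\Big(\frac{\alpha(\alpha-1)}2\br{N(x)}+\frac\alpha2\Sigma\Big)\ge\mathcal E^x\exp\Big(\frac{\alpha^2\Sigma}2+\frac{\alpha-1}{400}\Big)\,.
\]

Let $\zeta_k$ and $\zeta_k'$ be the averages of $\mathcal E^x$ and of $\mathcal E^x\ind_{\Omega_x}$ over $x\in Q'$. We have shown that $S_k^+\ge\frac12\zeta_k'e^{(\alpha-1)/400}$ and $\E[\zeta_k-\zeta_k']\to0$. Moreover $\E[\zeta_k\,|\,\cF_{t_k}]=1$, and $\E[\zeta_k^2]\le C$ by \eqref{eq:second}. Since $\P(E\,|\,\cF_{t_k})\to\P(E\,|\,\cF_{T-})$ in $L^2$, it follows that $\E[\zeta_k'\ind_E]\to\P(E)$. By Cauchy--Schwarz,
\[
\liminf_k\P\big(E\cap\{\zeta_k'>\tfrac12\}\big)\ge\P(E)^2/(4C)>0\,.
\]
This completes the proof.\qed

\subsection{Proof of Proposition~\ref{pr:refl}}
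If Theorem~\ref{th:no} fails, there are a deterministic disc $O_1$ and a constant $K$ such that
\[
E_1:=\{e^{-K}\sM\le\sZ_T\le e^K\sM\text{ on }O_1\}
\]
has positive probability. We may assume that the probability space is standard and carries both $\xi$ and the whole flow. Choose $c_0>0$ such that $\cA:=\{\xi:\P(E_1\,|\,\xi)\ge c_0\}$ has $\mu(\cA)>0$. Then, for every measurable set $\mathcal B$,
\begin{equation}\label{eq:AB}
\mu(\cA\cap\mathcal B)\le c_0^{-1}\,\P(E_1,\ \xi\in\mathcal B)\,.
\end{equation}
We recover the Gaussian field from logarithms of masses of small discs, an idea used in \cite{BSS23} for the Liouville measure.

\smallskip
\emph{Step 1: $e^{|h_v|}\in L^1(O_1)$ for every $v\in\mathbb V$.} Fix $i$, and let $e_i$ be the $i$-th unit vector. For $b>0$ small enough, $\mu(\cA\cap(\cA-be_i))>0$. Let $S\subset O_1$ be compact with $|S|>0$, and let $L_S=\log(e+1/|S|)$. By \eqref{eq:LX} and the logarithmic singularity of $\sK^{(2)}$, we have $\E[|S|/\sZ_T(S)]\le CL_S$. So \eqref{eq:AB} and Markov's inequality show that
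\[
(rL_S)^{-1}\le\sM(\xi)(S)/|S|\le r
\]
for all $\xi\in\cA$ outside a set of measure $C/r$. For some large $r$, not depending on $S$, these bounds therefore hold at both $\xi$ and $\xi+be_i$ with positive probability. If $h_i\ge u$ on $S$, or $h_i\le-u$ on $S$, then \eqref{eq:shift} gives $e^{bu}\le r^2L_S$. Hence the area of $\{|h_i|\ge u\}\cap O_1$ decays doubly exponentially in $u$, and the claim follows.

\smallskip
\emph{Step 2: the effect of a shift.} Let $O$ be a smaller disc concentric with $O_1$, and set
\[
\Theta_j(\xi;x):=\log\sM(\xi)(\varphi_x^j)+\tfrac12\log j\,.
\]
We claim that, for $v\in\mathbb V$,
\begin{equation}\label{eq:Theta}
\Theta_j(\xi+v;\cdot)-\Theta_j(\xi;\cdot)\longrightarrow h_v\qquad\text{in }L^1(E_1\times O)\,.
\end{equation}
The left side equals $\log\pi_x(e^{h_v})$, where $\pi_x$ is the normalised restriction of $\sM(\xi)$ to the disc of radius $e^{-j/2}$ around $x$. On $E_1$, $\pi_x$ is at most $e^{2K}$ times the analogous measure for $\sZ_T$. By stationarity, the mean of the latter is the translate by $x$ of a fixed probability measure. So for every Borel function $u\in L^1(O_1)$,
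\[
\E\Big[\ind_{E_1}\int_O|\pi_x(u)-u(x)|\dd x\Big]\le e^{2K}\sup_{|y|\le e^{-j/2}}\|u(\cdot+y)-u\|_{L^1(O)}\longrightarrow0\,.
\]
Taking $u=e^{h_v}$ gives \eqref{eq:Theta} in measure. Taking also $u=h_v$, the bounds $\pi_x(h_v)\le\log\pi_x(e^{h_v})\le\pi_x(e^{h_v})$ give uniform integrability.

\smallskip
\emph{Step 3: the limiting field.} On $E_1\times O$, the functions $D_j(x):=\log\big(\sZ_T(\varphi_x^j)/\sM(\varphi_x^j)\big)$ are bounded by $K$. By Mazur's lemma, suitable deterministic convex combinations of $D_j,D_{j+1},\dots$ converge in $L^2(E_1\times O)$ to some $D_\infty$ with $|D_\infty|\le K$. Let $\tilde\Theta_j$ be the same combinations of the $\Theta_j$. By \eqref{eq:Theta}, Corollaries~\ref{co:ball} and~\ref{co:H}, and \eqref{eq:poly}, for $\psi\in L^\infty(O)$ and $v\in\mathbb V$ we have
\[
\int\tilde\Theta_j(\xi+v;x)\,\psi(x)\dd x\longrightarrow H(\psi)+\int(h_v-D_\infty)\,\psi\qquad\text{in probability on }E_1\,.
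\]
By \eqref{eq:AB}, the sequence $\int\tilde\Theta_j(\cdot\,;x)\psi(x)\dd x$ is Cauchy in $\mu$-measure on each set $\cA+v$. These sets cover almost every point. So the sequence has a limit $\Theta(\xi;\psi)$, linear in $\psi$, and almost surely
\begin{equation}\label{eq:Theta2}
\Theta(\xi+v;\psi)=\Theta(\xi;\psi)+\int h_v\psi\,,\qquad\Theta(\xi;\psi)=H(\psi)-\int D_\infty\psi\ \text{ on }E_1\,.
\end{equation}
The first identity is obtained on $\cA$, and it extends to the translates of $\cA$ because $h_v$ is additive in $v$.

\smallskip
\emph{Step 4: reflection.} Choose $v\in\mathbb V$ with $\mu(\cA\cap(v-\cA))>0$. By \eqref{eq:Theta2}, the sum $\Theta(\xi;\psi)+\Theta(v-\xi;\psi)$ is invariant under $\mathbb V$. It is therefore a.s.\ equal to a constant $\mathfrak m(\psi)$.

Given $\xi$, draw independently a second sample point from the conditional law of $\P$ given that the Gaussian sequence equals $v-\xi$. Mark its attributes with primes. Its law is absolutely continuous with respect to $\P$, and $E:=E_1\cap E_1'$ has probability at least $c_0^2\,\mu(\cA\cap(v-\cA))>0$. On $E$ we have
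\[
H(\psi)+H'(\psi)=\mathfrak m(\psi)+\int(D_\infty+D_\infty')\,\psi\,.
\]
By \eqref{eq:H}, the left side is tight over $\|\psi\|_{L^2}\le1$. So the linear functional $\mathfrak m$ is bounded in the $L^2$ norm, and it is given by an element of $L^2(O)$.\qed

\section{Proof of Theorem~\ref{th:yes}: coupling via the martingale measure}\label{sec:yes}

We extract independent Gaussian variables from $W$ by stopping it in small boxes, in the spirit of Knight's theorem. We then compare the two size-biased laws, as in Kakutani's criterion and its martingale form, see \cite[Chapter~IV]{JS03}.

\subsection{The coupling}
Fix a large $j_0$. For $j\ge j_0$ let $n_j=\lceil j^{1/10}\rceil$. Partition $I_j\times\R^2$ into boxes, called of level $j$, using $n_j$ equal time intervals and squares of side $e^{-j/2}/n_j$. For such a box $B$, with spatial centre $z_B$, put
\[
m_B:=M_{t_j}(z_B)\,,\qquad v_B:=\frac{4\pi}j\,|B|\,,\qquad a_B:=v_B\wedge\frac{A(B)}{m_B^2}\,.
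\]
Let $\tau_B\le\infty$ be the first time $t$ at which $A(\ind_B\ind_{[0,t]})=m_B^2v_B$. Let $\mathsf w_B$ be an independent Brownian motion which runs only during $I_{j+1}$ and has total variance one. Define
\[
\xi_B(t):=\frac1{\sqrt{v_B}}\Big(\frac1{m_B}\int\ind_B\ind_{[0,t\wedge\tau_B]}\dd W+\sqrt{v_B-a_B}\;\mathsf w_B(t)\Big)\,.
\]

Complete the functions $\ind_B/\sqrt{|B|}$ to an orthonormal basis $(\mathsf e_i)$ of $L^2((T-1/e,T)\times\R^2)$, each element being supported in one box or in $\{t<t_{j_0}\}$. To each added element attach a further independent Brownian motion $\xi_i$ of total variance one. It runs during $I_j$ if $\mathsf e_i$ has level $j$, and during $I_{j_0}$ if $\mathsf e_i$ is supported in $\{t<t_{j_0}\}$. Let $(\mathcal G_t)$ be the enlarged filtration.

The $\xi_i$ are orthogonal continuous martingales, each with total bracket exactly one. Applying It\^o's formula to their joint characteristic function, we see that the $\xi_i(T)$ are i.i.d.\ standard Gaussians. Let
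\[
\gamma_x(t,z):=\sqrt{4\pi/\lambda_t}\;g_{T-t}(x-z)\,,\qquad h_i(x):=\iint\gamma_x\,\mathsf e_i\,.
\]
Then $\sum_ih_i(x)h_i(y)=\iint\gamma_x\gamma_y=\mathsf k(x-y)$, see \eqref{eq:k}. We realise $\sM^*$ as the chaos of $\sum_ih_i\,\xi_i(T)$. Since $e^{\mathsf k}$ is locally integrable, $\sM^*$ is the $L^2$ limit of the chaos measures built from finitely many levels. Consequently, for $t<T$,
\[
\E[\sM^*(\mathrm dx)\,|\,\mathcal G_t]=M_t^*(x)\dd x\,,\qquad M_t^*:=e^{\sX_t-\frac12\br\sX_t}\,,\qquad\sX_t(x):=\sum_ih_i(x)\,\xi_i(t)\,.
\]
Likewise $\E[\sZ_T(\mathrm dx)\,|\,\mathcal G_t]=M_t(x)\dd x$.

\subsection{The bracket of the difference}
Let $\bar g_B$ be the average of $\sqrt{j/4\pi}\,\gamma_x$ over $B$. Then $\sum_B\bar g_B^2v_B\le1/j$, where the sum is over level $j$. Up to a finite initial term, $\br{N(x)-\sX(x)}_T$ equals $\sum_{j\ge j_0}d_j(x)$, where
\begin{align*}
d_j(x):={}&\sum_B\int_B\Big(\frac{g_{T-t}(x-z)}{M_t(x)}-\frac{\bar g_B\ind_{t\le\tau_B}}{m_B}\Big)^2A(\mathrm dt,\mathrm dz)\\
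&+\sum_B\bar g_B^2\,(v_B-a_B)+\sum_B\iint_B\Big(\gamma_x-\sqrt{4\pi/j}\,\bar g_B\Big)^2.
\end{align*}
Note that $d_j(x)$ is $\cF_{t_{j+1}}$-measurable.

\begin{lemma}\label{le:d}
Outside a negligible event, $d_j(x)\le Cj^{-11/10}$.
\end{lemma}

\begin{proof}
The last sum is $O(j^{-1}n_j^{-2})$, by the smoothness of $\gamma_x$. Call $B$ \emph{near} if $|z_B-x|\le e^{-j/2}\log j$. There are polynomially many near boxes. So we may assume that $\mathsf G_j(x,0)$ holds, and that $\mathsf G_j(z_B,ce^{2j}\ind_B)$ holds for every near $B$. Since $|B|$ is of order $e^{-2j}j^{-3/10}$, \eqref{eq:good} gives
\[
A(B)=m_B^2v_B\big(1+O(j^{-1/10})\big)\,.
\]
On a near box we also have $M_t(x)=m_B(1+O(j^{-1/4}))$ and $g_{T-t}(x-z)=\bar g_B(1+O(j^{-1/10}\log^2j))$. Treating $t\le\tau_B$ and $t>\tau_B$ separately, we see that a near box contributes at most $Cj^{-1/10}\bar g_B^2v_B$ to the first two sums. The other boxes contribute in total at most
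\[
2\sum_{B\text{ not near}}\int_B\frac{g_{T-t}(x-z)^2}{M_t(x)^2}\dd A+3\sum_{B\text{ not near}}\bar g_B^2v_B\le Ce^{-c\log^2j}\,\big(\rho_j(x)+1\big)\,.\qedhere
\]
\end{proof}

\subsection{Conclusion}
Let $O$ be a unit square, with Borel $\sigma$-field $\mathcal B(O)$. On the product of the probability space with $O$, consider the probability measures
\[
\Q:=\mathrm d\P\;\sZ_T(\mathrm dx)\,,\qquad\Q^*:=\mathrm d\P\;\sM^*(\mathrm dx)\,.
\]
On $\mathcal G_t\otimes\mathcal B(O)$, for $t<T$, they have the positive densities $M_t(x)$ and $M^*_t(x)$ with respect to $\P\otimes\mathrm dx$. At $t=t_{j+1}$ both densities have second moments bounded by a power of $j$. So the exceptional events of Lemma~\ref{le:d} remain negligible under $\Q$ and $\Q^*$. By Borel--Cantelli, $\br{N-\sX}_T<\infty$ almost surely under both.

Now write
\[
\log(M_t/M_t^*)=\big(N_t-\sX_t-\br{N-\sX,N}_t\big)+\tfrac12\br{N-\sX}_t\,.
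\]
By Girsanov's theorem, the first term is a continuous $\Q$-local martingale on $[0,T)$ with bracket $\br{N-\sX}$. Hence $M_t/M_t^*$ has a finite limit $\Q$-a.s. A likelihood ratio which stays finite under $\Q$ has no singular part in the limit, so $\Q\ll\Q^*$ on $\mathcal G_{T-}\otimes\mathcal B(O)$. Exchanging the roles, we get $\Q^*\ll\Q$.

Let $\varrho\in(0,\infty)$ be the density of $\Q$ with respect to $\Q^*$. Both $\sM^*$ and, by continuity, $\sZ_T$ are $\mathcal G_{T-}$-measurable. Hence $\sZ_T=\varrho\,\sM^*$ on $O$ almost surely. Countably many squares cover the plane, and the theorem follows.\qed

\section{Proof of Theorem~\ref{th:mom}: moments via a recursion over scales}\label{sec:mom}

Fix $p_1,\dots,p_n\in\R$. For $\vec x\in(\R^2)^n$ let $\Pi_t:=\prod_iM_t(x_i)^{p_i}$ and $b_j(\vec x):=\E[\Pi_{t_j}]$. The function $b_j$ is continuous. By \eqref{eq:poly} and the inequalities of H\"older and Jensen, $cj^{-C}\le b_j\le Cj^C$ uniformly in $\vec x$. It\^o's formula gives
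\[
b_{j+1}-b_j=\E\int_{I_j}\Pi_t\dd S_t\,,\qquad S:=\sum_{i<l}p_ip_l\,\br{N(x_i),N(x_l)}+\sum_i\frac{p_i(p_i-1)}2\,\br{N(x_i)}\,.
\]
Outside a negligible event, Propositions~\ref{pr:flat} and~\ref{pr:A} give $\Pi_t=\Pi_{t_j}(1+O(j^{-2/5}))$ on $I_j$. By Corollary~\ref{co:br}, outside a negligible event $S$ has total variation $O(1/j)$ on $I_j$, and $\Delta_jS=s_j(\vec x)+O(j^{-7/5})$, where
\[
s_j(\vec x):=\sum_{i<l}p_ip_l\,c_j(x_i-x_l)+\sum_i\frac{p_i(p_i-1)}{2j}\,.
\]
Negligible events contribute $O(j^{-2}b_j)$. Therefore $\log b_{j+1}-\log b_j=s_j+O(j^{-7/5})$, uniformly in $\vec x$. The errors are summable, so
\begin{equation}\label{eq:unif}
\log b_j-\sum_{j_0\le i<j}s_i\quad\text{converges uniformly to a bounded continuous function.}
\end{equation}

Take $n=1$ and $p_1=p$. Then \eqref{eq:unif} says that $j^{-p(p-1)/2}\,\E[M_{t_j}(0)^p]$ has a limit in $(0,\infty)$. Corollary~\ref{co:ball} and \eqref{eq:poly} show that $\E[\sZ_T(\varphi_\eps)^p]\sim\E[M_{t_j}(0)^p]$ for $j=\lfloor2\log\frac1\eps\rfloor$. This proves \eqref{eq:cp}.

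Now take all $p_i=1$ and write $b_j^{(n)}$ for $b_j$. This is the $n$-point kernel of $\sZ_{t_j}$, convolved with $g_{e^{-j}}$ in each variable. Equivalently, it is the diagram series for $\sK^{(n)}$ with the first collision time restricted to exceed $e^{-j}$. So $b_j^{(n)}\uparrow\sK^{(n)}$ pointwise. In the ratio
\[
b_j^{(n)}(\vec x)\Big/\prod_{i<l}b_j^{(2)}(x_i,x_l)
\]
the sums in \eqref{eq:unif} cancel. Hence its logarithm converges uniformly to a bounded continuous function, which equals $\log\mathscr R^{(n)}$ at distinct points. At the origin, the previous paragraph gives
\[
\mathscr R^{(n)}(0)=\lim_{\delta\downarrow0}\frac{\E[\sZ_T(g_\delta)^n]}{\E[\sZ_T(g_\delta)^2]^{\binom n2}}\,.
\]
By \cite[Theorem~1.5]{CSZ23b}, there is $\eta>0$ such that this ratio is at least $1+\eta$ for all $n\ge3$ and all small $\delta$. So $\mathscr R^{(n)}(0)>1$.\qed

\begin{thebibliography}{CSZ23b}
\small

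\bibitem[BSS23]{BSS23} N.~Berestycki, S.~Sheffield, X.~Sun. Equivalence of Liouville measure and Gaussian free field. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 59 (2023).

\bibitem[B+26]{B+26} Q.~Berger, F.~Caravenna, J.~Clark, A.~Dunlap, Y.~Gu, Z.~Liu, S.~Nakajima, R.~Sun, L.-C.~Tsai, Z.~Xie, N.~Zygouras. The Critical 2D KPZ Process. arXiv:2610.31614.

\bibitem[CSZ19]{CSZ19} F.~Caravenna, R.~Sun, N.~Zygouras. The Dickman subordinator, renewal theorems, and disordered systems. \emph{Electron. J. Probab.} 24 (2019).

\bibitem[CSZ23a]{CSZ23a} F.~Caravenna, R.~Sun, N.~Zygouras. The critical 2d Stochastic Heat Flow. \emph{Invent. Math.} 233 (2023).

\bibitem[CSZ23b]{CSZ23b} F.~Caravenna, R.~Sun, N.~Zygouras. The critical 2d Stochastic Heat Flow is not a Gaussian Multiplicative Chaos. \emph{Ann. Probab.} 51 (2023).

\bibitem[CSZ25]{CSZ25} F.~Caravenna, R.~Sun, N.~Zygouras. Singularity and regularity of the critical 2D Stochastic Heat Flow. arXiv preprint (2025).

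\bibitem[Che23]{Che23} W.-K.~Chen. A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses. arXiv:2311.08351.

\bibitem[Che25]{Che25} Y.-T.~Chen. Semimartingale characteristics of the two-dimensional stochastic heat equation at criticality. arXiv:2504.21791.

\bibitem[CM24]{CM24} J.~Clark, B.~Mian. Continuum polymer measures corresponding to the critical 2d stochastic heat flow. arXiv preprint (2024).

\bibitem[CT25]{CT25} J.~Clark, L.-C.~Tsai. Conditional GMC within the stochastic heat flow. arXiv preprint (2025).

\bibitem[GN26]{GN26} S.~Ganguly, K.~Nam. Logarithmic intermittency of the critical 2D SHF. arXiv:2608.12270.

\bibitem[GQT21]{GQT21} Y.~Gu, J.~Quastel, L.-C.~Tsai. Moments of the 2D SHE at criticality. \emph{Probab. Math. Phys.} 2 (2021).

\bibitem[GT26]{GT26} Y.~Gu, L.-C.~Tsai. Log log fluctuations of the Stochastic Heat Flow. arXiv:2603.03246.

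\bibitem[JS03]{JS03} J.~Jacod, A.~N.~Shiryaev. \emph{Limit Theorems for Stochastic Processes}, 2nd ed. Springer (2003).

\bibitem[Kah85]{Kah85} J.-P.~Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985).

\bibitem[Kaz94]{Kaz94} N.~Kazamaki. \emph{Continuous Exponential Martingales and BMO}. Lecture Notes in Math. 1579, Springer (1994).

\bibitem[LX26]{LX26} Z.~Liu, Z.~Xie. Moments comparison inequalities for critical 2d Stochastic Heat Flow, polymers and GMC. arXiv:2609.12820.

\bibitem[LZ24]{LZ24} Z.~Liu, N.~Zygouras. On the moments of the mass of shrinking balls under the critical 2d Stochastic Heat Flow. arXiv preprint (2024).

\bibitem[Nak25]{Nak25} M.~Nakashima. Martingale measure associated with the critical 2d stochastic heat flow. arXiv:2503.20171.

\bibitem[SW20]{SW20} E.~Saksman, C.~Webb. The Riemann zeta function and Gaussian multiplicative chaos: statistics on the critical line. \emph{Ann. Probab.} 48 (2020).

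\bibitem[Sha16]{Sha16} A.~Shamov. On Gaussian multiplicative chaos. \emph{J. Funct. Anal.} 270 (2016).

\bibitem[Tsa24]{Tsa24} L.-C.~Tsai. Stochastic heat flow by moments. arXiv preprint (2024).

\end{thebibliography}

\end{document}
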